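# Exclusion Processes with Random Drift in Two and More Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In one dimension, an i.i.d. drift that takes both signs stops the current of the exclusion process, even when a single particle has nonzero speed. We prove that this blockage is absent in every dimension $d\ge 2$, when the drift acts along one axis and the remaining jumps are symmetric. At low density, the flux per particle tends to the speed of a single particle. Nonzero speed therefore implies the existence of a stationary distribution with nonzero flux. For $d\ge 6$ we also find all translation invariant stationary distributions: there is exactly one extremal one for each density.

## 1. Introduction

A dilute gas is expected to transport mass as independent particles do. Chayes and Liggett (2007) showed that this fails for the exclusion process in a one dimensional random environment. We prove here that it is true for the following extension of their model to higher dimensions.

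Write the sites of $Z^d$ as $z=(x,y)$ with $x\in Z$ and $y\in Z^{d-1}$, and put $e=(1,0)$. The lines $Z\times\{y\}$ are called *lanes*. The environment $\omega=(p_z)$ consists of i.i.d. variables in $(0,1)$, with joint law $\mathbb P$. A particle at $z$ tries to jump to $z+e$ at rate $p_z$, to $z-e$ at rate $q_z=1-p_z$, and to each neighbor in another lane at rate $\gamma>0$. The generator is

$$
\begin{aligned}
\mathcal L f(\eta)={}&\sum_z\big\{p_z\eta(z)[1-\eta(z+e)]+q_{z+e}\eta(z+e)[1-\eta(z)]\big\}[f(\eta_{z,z+e})-f(\eta)]\\
&+\gamma\sum_{\{z,z'\}}[f(\eta_{z,z'})-f(\eta)].
\end{aligned}
$$

The second sum is over bonds joining different lanes, and $\eta_{z,z'}$ is $\eta$ with the values at $z$ and $z'$ exchanged.

Suppose for a moment that $d=1$, that $p_0-\frac12$ takes both signs, and that $\mathbb E\log(p_0/q_0)\neq0$. Chayes and Liggett proved that independent particles then have a stationary distribution with nonzero flux, while every stationary distribution of the exclusion process is reversible. When the drift is uniformly positive, a current exists, but Tripathy and Barma (1998) predicted a flat piece in the flux curve and an interval of forbidden densities. Bahadoran and Bodineau (2018) proved the existence of the flat piece for the totally asymmetric process with dilute disorder. Whether all densities occur in equilibrium is posed as an open question for attractive systems in Bahadoran, Guiol, Ravishankar and Saada (2017).

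Outside one dimension, Ramaswamy and Barma (1987) argued on physical grounds that exclusion particles carry a current through a random network. The rigorous work of Bramson and Liggett (2005) on $Z^d$, and of Amir, Bahadoran, Busani and Saada (2021) on finitely many lanes, concerns processes with stationary product measures. No such measures are available here. We know of no earlier proof, for an environment of the kind considered here, that there is any stationary distribution other than the mixtures of the empty and full configurations. The difficulty is that weak limits could be such mixtures, as they are in the one dimensional case just described.

Let $\mathcal S$ be the set of translation invariant laws of $(\omega,\eta)$ whose first marginal is $\mathbb P$. For $\mu\in\mathcal S$, let $\mu S(t)$ be the law of $(\omega,\eta_t)$, and define the flux by

$$
\phi(\mu)=\int\big\{p_0\eta(0)[1-\eta(e)]-q_e\eta(e)[1-\eta(0)]\big\}\,d\mu. \tag{1.1}
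$$

We say that $\mu$ has *density* $\rho$ if $n^{-1}\sum_{x=1}^n\eta(x,0)\to\rho$ almost surely. An example is $\mathbb P\times\nu_\rho$, where $\nu_\rho$ is the Bernoulli product measure.

A single particle performs a random walk $(X_t,Y_t)$ in the random environment. It has a deterministic speed $v=\lim X_t/t\in[-1,1]$; see Lemma 2. Our main result makes no further assumption on the law of $p_0$ or on $\gamma$.

**Theorem 1.** *Let $d\ge2$. For every $\epsilon>0$ there is a $\rho_0>0$ such that, if $\mu\in\mathcal S$ has density $\rho\in(0,\rho_0]$, then*

$$
\limsup_{T\to\infty}\Big|\frac1T\int_0^T\phi(\mu S(t))\,dt-v\rho\Big|\le\epsilon\rho .
$$

The order of the limits is the point: time tends to infinity first. For $d=1$ the statement is false.

Call $\mu\in\mathcal S$ an *equilibrium* if $\mu S(t)=\mu$ for all $t$. In that case, for almost every $\omega$, the conditional law of $\eta$ given $\omega$ is stationary for $\mathcal L$, and its flux per lane is $\phi(\mu)$. The next statement is the analogue for our model of Proposition 3.1 of Bahadoran, Guiol, Ravishankar and Saada (2014).

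**Proposition 1.** *For each $\rho$ there is at most one equilibrium $\mu_\rho$ of density $\rho$. If $\mathcal R$ is the set of $\rho$ for which it exists, then every equilibrium is a mixture of $\{\mu_\rho,\rho\in\mathcal R\}$.*

This leaves open the possibility that $\mathcal R=\{0,1\}$. Theorem 1 excludes it whenever one particle has nonzero speed.

**Corollary 1.** *If $d\ge2$ and $v\ne0$, there is a $\rho\in\mathcal R\cap(0,1)$ such that $\phi(\mu_\rho)$ is nonzero and has the sign of $v$. In particular, for almost every $\omega$ there is a nonreversible stationary distribution.*

If $p_0$ is bounded away from $0$ and $1$, the recent preprint OpenAI (2026b) shows that $v\neq0$ as soon as $X_t\to+\infty$ a.s. or $X_t\to-\infty$ a.s. We do not use that result. For weakly coupled lanes there is an explicit condition. It is the transience criterion of Solomon (1975), under which Chayes and Liggett found a current for independent particles.

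**Theorem 2.** *Let $d\ge2$, let $p_0$ be bounded away from $0$ and $1$, and suppose that $\mathbb E\log(p_0/q_0)\ne0$. For all sufficiently small $\gamma>0$ there is an equilibrium whose flux is nonzero and has the sign of $\mathbb E\log(p_0/q_0)$.*

In high dimensions we can determine all equilibria, whether or not $v=0$. No density is forbidden.

**Theorem 3.** *If $d\ge6$, then $\mathcal R=[0,1]$, and $(\mathbb P\times\nu_\rho)S(t)\to\mu_\rho$ weakly for every $\rho$. Under $\mu_\rho$, the variance of $\sum_{x=1}^n\eta(x,0)$ is at most $C(d,\gamma)n$. Moreover, $\phi(\mu_\rho)/\rho\to v$ as $\rho\downarrow0$.*

**Remark.** Infinitely many lanes are needed. Suppose there are $w<\infty$ lanes and $p_0-\frac12$ takes both signs. There are then arbitrarily long stretches of columns in which all $p_z\ge\frac12$. The stationary flux through a bond $(z,z+e)$ in such a stretch is at least $\frac12E[\eta(z)-\eta(z+e)]$. Summing over a stretch of length $n$ shows that the total flux is at least $-w/2n$. The opposite bound is obtained in the same way, so the flux vanishes. This is the argument of Chayes and Liggett's Proposition 1.

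Section 2 contains preliminary estimates. Theorem 1 is proved in Section 3; Proposition 1, Corollary 1 and Theorem 2 in Section 4; and Theorem 3 in Section 5. The constant symmetric rates between lanes are used throughout, so the results do not cover disorder in all directions. We also do not know whether $\mathcal R=[0,1]$ for $2\le d\le5$.

## 2. Transverse motion and systems of finitely many particles

We write $P^\omega,E^\omega$ for probabilities and expectations in a fixed environment, and $P,E$ when the environment is averaged as well. Unless stated otherwise, $c$ and $C$ depend only on $d$ and $\gamma$. The norm $|\cdot|$ is the supremum norm.

Construct the process from independent Poisson marks. There are arrows from $z$ to $z+e$ at rate $p_z$, arrows from $z$ to $z-e$ at rate $q_z$, and stirring marks at rate $\gamma$ on each bond between lanes. Particles are labelled, and each is of first or second class. First class outranks second class, which outranks a hole. A stirring mark always exchanges the contents of its two sites. An arrow exchanges them when the content of its tail outranks that of its head.

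The first class particles form an exclusion process, and so do all the particles together. Let $(X_i(t),Y_i(t))$ be the position of particle $i$. Whatever the environment and the other particles, $Y_i$ is a simple random walk on $Z^{d-1}$ with rate $\gamma$ per bond, and $X_i$ jumps in each direction at rate at most $2$. We write $P_y$ for the law of this simple random walk started at $y$. Its displacement at time $t$ has independent coordinates, whose laws are symmetric, unimodal and bounded by $Ct^{-1/2}$.

Part (a) below is a version of the comparison between symmetric exclusion and independent particles in Proposition 1.7 of Chapter VIII of Liggett (1985).

**Lemma 1.** *Fix $\omega$, the initial positions and classes, a set $A$ of particles, and $B\subset Z^{d-1}$.*

*(a) For $g:Z^{d-1}\to[0,1]$, we have $E^\omega\prod_{i\in A}g(Y_i(t))\le\prod_{i\in A}E^\omega g(Y_i(t))$.*

*(b) Let $V=\#\{i\in A:Y_i(t)\in B\}$. If $E^\omega V\ge m$, $m\le M$ and $u,M>0$, then $P^\omega(V\le m-u)\le e^{-u^2/2M}$.*

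*(c) For every $i$, $P^\omega(Y_i(t)\in B,\ X_i(t)\le X_i(0)-3t)\le e^{-t/5}P^\omega(Y_i(t)\in B)$.*

*Proof.* For (a) we may take $A$ finite. Put $g_s(y)=E_y\,g(Y_{t-s})$. For independent walks, $\prod_{i\in A}g_s(Y_i(s))$ would be a martingale. Its drift in our process differs only through stirring bonds occupied at both ends by particles of $A$, in lanes $y$ and $y'$ say. The exchange leaves the product unchanged. The two independent jumps would instead contribute $\gamma[g_s(y)-g_s(y')]^2$ times the other factors. Hence the product is a supermartingale, which gives (a).

For (b) we may assume $m\ge0$. By (a),

$$
E^\omega e^{-\lambda V}\le e^{-(1-e^{-\lambda})m}\le e^{-\lambda m+\lambda^2M/2}.
$$

Apply Markov's inequality with $\lambda=u/M$.

For (c), take $g=1_B$, and let $L_s$ count the left jumps of particle $i$. These never occur at the same time as a jump of $Y_i$. So $g_s(Y_i(s))(3/2)^{L_s}e^{-s}$ is a supermartingale. Since $3\log(3/2)>6/5$, (c) follows. ∎

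The motion of one particle has a useful monotonicity. Given $\omega$ and the path $Y$, attach to each $x\in Z$ a rate one Poisson process with uniform marks. When a mark $U$ occurs at $x$ at time $s$, a walker at $x$ steps right if $U\le p_{(x,Y_s)}$, and left otherwise. This constructs the first coordinates $X^x$ for all starting points in a lane at once, and

$$
X^x_t\le X^{x'}_t\quad\text{whenever }x\le x'. \tag{2.1}
$$

**Lemma 2.** *For a single particle, $X_t/t$ converges a.s. and in $L^1(P)$ to a constant $v\in[-1,1]$.*

*Proof.* The total jump rate is constant, and the jump chain is a walk in an elliptic i.i.d. environment. Let $A_\pm=\{X_t\to\pm\infty\}$. It is known that $P(A_+\cup A_-)\in\{0,1\}$, and that $X_t/t\to v_+1_{A_+}-v_-1_{A_-}$ a.s. for some constants $v_\pm$. See Sznitman and Zerner (1999), Zerner and Merkl (2001) and Zerner (2002). It remains to show that $A_+$ and $A_-$ cannot both have positive probability. This is a case of the zero-one laws of Zerner and Merkl (2001) and OpenAI (2026a), but (2.1) gives a short proof.

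Given $\omega$ and $Y$, the variable $X_1$ takes every integer value with positive probability. By the Markov property and the translation invariance of $\mathbb P$, the event $\{P(A_+\mid Y)>0\}$ is therefore invariant under $Y\mapsto Y_{1+\cdot}-Y_1$. So it is trivial, and the same holds for $A_-$.

Given $Y$, the sequences $1\{X^x_t\to\pm\infty\}$, $x\in Z$, are factors of an i.i.d. sequence, and hence ergodic. If $P(A_+)P(A_-)>0$, there would thus be $x<x'$ with $X^x_t\to+\infty$ and $X^{x'}_t\to-\infty$. This contradicts (2.1).

Finally, $|X_t-X_0|$ is dominated by a Poisson variable of mean $t$. This gives convergence in $L^1$ and $|v|\le1$. ∎

Let $\Lambda(K,T)=\{(x,y):|x|\le KT,\ |y|\le K\sqrt T\}$, and define

$$
\mathcal E_T(n,K)=\max\ T^{-1}E^\omega|X_i(T)-X_i(0)-vT|.
$$

The maximum is over initial configurations of at most $n$ particles, all of first class and all in $\Lambda(K,T)$, and over their particles $i$.

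**Lemma 3.** *If $d\ge2$, then $\mathbb E\,\mathcal E_T(n,K)\to0$ as $T\to\infty$, for all $n$ and $K$.*

*Proof.* First take $n=1$. Let $\theta_t(x,y)=t^{-1}E^\omega|X_t-x-vt|$ for a particle started at $(x,y)$. By Lemma 2, $\mathbb E\theta_t(x,y)=\mathbb E\theta_t(0,0)\to0$.

Fix $\alpha\in(0,1)$. For $t\ge1$, let $G$ be the set of multiples of $\lceil\alpha t\rceil$ in $[-(K+3)t,(K+3)t]$. Start in $\Lambda(K,t)$ and apply the Markov property at time $\alpha t$. Except with probability at most $\alpha$, the first coordinate then lies between two consecutive points of $G$, and (2.1) compares it with walks started from those points. This gives

$$
\theta_t(x,y)\le5\alpha+\frac1t+\sum_{y'}P_y(Y_{\alpha t}=y')\sum_{x'\in G}\theta_{(1-\alpha)t}(x',y').
$$

The size of $G$ is bounded in $t$. By unimodality, so is $\sum_{y'}\max_{|y|\le K\sqrt t}P_y(Y_{\alpha t}=y')$. Hence $\limsup\mathbb E\,\mathcal E_t(1,K)\le5\alpha$, and $\alpha$ is arbitrary.

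For general $n$, fix an integer $m$ and divide $[0,T]$ into $m$ steps of length $t=T/m\ge1$. Call a step *free* if particle $i$ starts it in $\Lambda(K+m,T)$ and shares a lane with no other particle during it. On a free step, particle $i$ follows the path that a lone particle would follow with the same marks. So the free steps contribute at most $\mathcal E_t(1,m(K+m))$ to $\mathcal E_T(n,K)$.

Consider the step starting at time $lt$, where $l\ge1$, and put $r=\lceil m^{1/6}\sqrt t\,\rceil$. Particle $i$ starts it outside $\Lambda(K+m,T)$ with probability at most $C/m$.

Take another particle $j$. If the first coordinates of $Y_i(lt)$ and $Y_j(lt)$ differ by at most $3r$, they lie in a common interval $[3ru,3ru+6r]$, $u\in Z$. By Lemma 1(a), summed over $u$, this has probability at most $Cr/\sqrt{lt}\le Cm^{1/6}l^{-1/2}$. Otherwise, the two particles can share a lane during the step only if $Y_i$ or $Y_j$ moves by more than $r$. That has probability at most $Ct/r^2\le Cm^{-1/3}$.

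The expected fraction of steps that are not free is therefore at most $Cnm^{-1/3}$. The displacement of $X_i$ in one step has $L^2$ norm at most $Ct$. By the Schwarz inequality,

$$
\mathcal E_T(n,K)\le\mathcal E_{T/m}(1,m(K+m))+Cn^{1/2}m^{-1/6}.
$$

Take expectations, and let $T\to\infty$ and then $m\to\infty$. ∎

## 3. The flux at low density

This section contains the proof of Theorem 1. We follow a function $W$ of the configuration, modelled on the Hopf–Lax formula for height functions; compare Seppäläinen (1999). We show that, in a frame moving at speed $v$, it is almost a supersolution of the heat equation in the transverse variables. Lemma 3 gives this on a first scale, and an induction carries it to all scales. The induction allows one bad region per scale, as in Berger, Drewitz and Ramírez (2014).

Fix a positive integer $b$ and a real number $\tau\in[b^2,2b^2]$. The constants $c,C$ do not depend on them. For $a\in Z^{d-1}$, let $B_a=ba+\{0,\dots,b-1\}^{d-1}$, and call $Z\times B_a$ *tube* $a$. For real $N\ge1$, put

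$$
\pi_N(a,a')=\min_{y\in B_{a'}}P_y(Y_{N\tau}\in B_a),\qquad \pi_Nf(a)=\sum_{a'}\pi_N(a,a')f(a').
$$

The Markov property gives $\pi_N^k\le\pi_{kN}$ for integers $k\ge1$. We also have

$$
1-CN^{-1/2}\le\sum_{a'}\pi_N(a,a')\le1,\qquad\sum_{a'}\max_{y\in B_{a'}}P_y(Y_{N\tau}\in B_a)\le C. \tag{3.1}
$$

Indeed, both sums factor over coordinates. In one coordinate, $y\mapsto P_y(Y_{N\tau}\in B_a)$ is unimodal and at most $CN^{-1/2}$. So its oscillations on the blocks sum to at most $CN^{-1/2}$, while its averages on the blocks sum to $1$.

Bounding a minimum by an average and using the symmetry of $Y$, we get, for every set $Q$ of tubes,

$$
\pi_N1_Q(a)\le\max_{y\in B_a}P_y\Big(Y_{N\tau}\in\bigcup_{a'\in Q}B_{a'}\Big). \tag{3.2}
$$

Finally, with $R_N=N^{9/16}$, the usual exponential bound gives

$$
P_0\Big(\sup_{s\le N\tau}|Y_s|\ge bR_N/4\Big)\le Ce^{-cN^{1/8}}. \tag{3.3}
$$

For real $x$, let $h(\eta;x,a)$ be the number of particles of $\eta$ in tube $a$ with first coordinate greater than $x$. Define

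$$
W(\eta;x,a)=\min_{j=0,1,2,\dots}\big[h(\eta;x+j\tau,a)+j\big].
$$

Then $W$ is increasing in $\eta$, and $W\le h$. If $\xi$ is supported in the slab $(x,x+4N\tau]\times Z^{d-1}$, then

$$
W(\xi;x,a)\le\lceil4N\rceil\le5N. \tag{3.4}
$$

Fix $\epsilon\in(0,1)$ and put $\epsilon_N=\epsilon-N^{-1/20}$. We consider only $N$ so large that $\epsilon_N\ge\epsilon/2$, and we write $T=N\tau$. Say that an environment $\omega$ *conducts at $(x,a)$ on scale $N$* if, for every initial configuration $\xi$ supported in $(x,x+4T]\times Z^{d-1}$,

$$
P^\omega\Big(h(\xi_T;x+vT,a)<\pi_N[W(\xi;x,\cdot)](a)-\epsilon_NN\Big)\le N^{-3}. \tag{3.5}
$$

Call $(x,a)$ *$N$-good* for $\omega$ if every environment that agrees with $\omega$ in the tubes $a'$ with $|a'-a|\le R_N$ conducts at $(x,a)$ on scale $N$. Otherwise call it *$N$-bad*. This event depends only on the environment in those tubes. It is the projection of a Borel set, and so is measurable for the completion of $\mathbb P$.

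**Proposition 2.** *There are $N_0$ and $b_0$ such that, for all $b\ge b_0$, $\tau\in[b^2,2b^2]$, $N\ge N_0$, $x$ and $a$,*

$$
\mathbb P\big((x,a)\text{ is }N\text{-bad}\big)\le N^{-5d}.
$$

The following lemma puts (3.5) into a form that can be iterated. It also limits the loss in an arbitrary environment.

**Lemma 4.** *Let $N$ be sufficiently large, and let $M\le15N^{5/4}$ be a positive integer. Fix $\omega,x,a$ and an initial configuration $\eta$ with finitely many particles in each tube. Put $w=W(\eta;x,\cdot)\wedge M$ and*

$$
\delta=\pi_Nw(a)-\big[W(\eta_T;x+vT,a)\wedge M\big].
$$

*(a) In all cases, $P^\omega(\delta>6N)\le\exp(-N^{1/5})$.*

*(b) If $\omega$ conducts on scale $N$ at $(x+j\tau,a)$ for $0\le j<M$, then $P^\omega(\delta>\epsilon_NN+N^{3/4})\le1/N$.*

*Proof.* Keep only the $M$ rightmost particles in each tube, breaking ties arbitrarily. This leaves $w$ unchanged and can only decrease $\eta_T$. So assume that each tube initially has at most $M$ particles.

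Let $x_j=x+j\tau$. We need a lower bound on $h(\eta_T;x_j+vT,a)+j$ for each $j$. Since $\pi_Nw\le M$, only $j<M$ need be considered.

Fix such a $j$, and discard the particles at or to the left of $x_j$. Give first class to the configuration $\xi$ of particles in $(x_j,x_j+4T]\times Z^{d-1}$. Give second class to the set $A$ of particles further to the right, and let $\alpha(a')$ be their initial number in tube $a'$. For all $l\ge0$ we have $h(\xi;x_{j+l},\cdot)+\alpha\ge h(\eta;x_{j+l},\cdot)$. Therefore

$$
W(\xi;x_j,\cdot)+\alpha+j\ge w. \tag{3.6}
$$

The number of particles of $A$ in tube $a$ at time $T$ has mean at least $\pi_N\alpha(a)$, and $\pi_N\alpha(a)\le M$. By Lemma 1(b), this number is at least $\pi_N\alpha(a)-N^{3/4}$, except with probability $\exp(-N^{1/4}/30)$.

Since $v\le1$, a particle of $A$ that ends at or to the left of $x_j+vT$ has moved left by at least $3T$. By Lemma 1(c) and (3.1), the probability that some such particle ends in tube $a$ is at most $CMe^{-N/5}$. Outside these two exceptional events,

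$$
h(\eta_T;x_j+vT,a)\ge h(\xi_T;x_j+vT,a)+\pi_N\alpha(a)-N^{3/4}.
$$

Because $\pi_N$ has total mass at most one, (3.6) now gives

$$
\pi_Nw(a)-\big[h(\eta_T;x_j+vT,a)+j\big]\le\pi_N[W(\xi;x_j,\cdot)](a)-h(\xi_T;x_j+vT,a)+N^{3/4}.
$$

The right side is at most $6N$ by (3.4). Under the assumption in (b), it is at most $\epsilon_NN+N^{3/4}$, except with probability $N^{-3}$. A union bound over $j<M$ proves both statements. ∎

*Proof of Proposition 2.* We first choose $N_0$, depending only on $d,\gamma,\epsilon$, so large that all inequalities below that are asserted for large $N$ hold for $N\ge N_0$. We then choose $b_0$.

*The first scales.* Let $N_0\le N\le N_0^2$. Let $\omega'$ agree with $\omega$ in the tubes within distance $R_N$ of $a$, and let $\xi$ be as in (3.5).

In each tube $a'$ with $|a'-a|\le R_N/2$, select $(W(\xi;x,a')-1)^+$ particles to the right of $x+\tau$. The term $j=1$ in the definition of $W$ shows that this is possible. Discard all other particles. The number left is at most some $n=n(d,N_0)$. They lie in a fixed translate of $\Lambda(K,T)$, with $K=K(N_0)$.

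Run these particles in $\omega'$. By (3.2)–(3.4), the expected number in tube $a$ at time $T$ is at least $\pi_N[W(\xi;x,\cdot)](a)-2$. For large $N$ we have $2+N^{3/4}\le\epsilon_NN$. So the event in (3.5) requires one of the following:

1. The number in tube $a$ at time $T$ is less than $\pi_N[W(\xi;x,\cdot)](a)-2-N^{3/4}$.
2. Some particle leaves the tubes within distance $R_N$ of $a$ by time $T$.
3. No particle leaves those tubes, and $X_i(T)-X_i(0)<vT-\tau$ for some $i$.

The first has probability at most $\exp(-N^{1/2}/10)$, by Lemma 1(b). The second has probability at most $CN(R_N+1)^{d-1}e^{-cN^{1/8}}$, by (3.3). For large $N$, both bounds are less than $N^{-3}/3$.

The third event has the same probability in $\omega'$ as in $\omega$. By Markov's inequality, this is at most $nN\mathcal E_T(n,K)$, evaluated at a translate of $\omega$. This bound does not depend on $\omega'$ or $\xi$. Hence

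$$
\mathbb P\big((x,a)\text{ is }N\text{-bad}\big)\le3nN^4\,\mathbb E\,\mathcal E_T(n,K).
$$

Since $T\ge b^2$, Lemma 3 gives a $b_0$ such that the right side is at most $N^{-5d}$ for all $b\ge b_0$ and $N\in[N_0,N_0^2]$.

*The induction step.* Let $N'>N_0^2$, and put

$$
k=\lceil(N')^{1/5}\rceil,\qquad N=N'/k,\qquad M=\lceil4N'\rceil,\qquad R'=R_{N'}.
$$

Then

$$
N_0\le N\le N'/2,\qquad N^{1/4}\le k\le3N^{1/4},\qquad M\le15N^{5/4},\qquad R_N\le R'/2.
$$

It is enough to deduce the assertion for $N'$ from the assertion for $N$. We may take $a=0$, and we continue to write $T=N\tau$.

Consider the points

$$
(x+ivT+j\tau,\ a),\qquad0\le i<k,\quad0\le j<M,\quad|a|\le R'/2. \tag{3.7}
$$

For large $N$ there are at most $N^{d+1}$ of them. Two of them whose tubes are more than $2R_N$ apart are $N$-bad independently. The probability that there is such a bad pair is at most

$$
N^{2d+2}N^{-10d}\le(N')^{-5d}.
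$$

Suppose there is no such pair. The tubes of all $N$-bad points in (3.7) then lie in a cube $Q$ of radius $2R_N$. We will show that $(x,0)$ is $N'$-good.

Let $\omega'$ agree with $\omega$ in the tubes $|a|\le R'$. It conducts on scale $N$ at every point of (3.7) with $a\notin Q$. Run the process in $\omega'$ from a configuration $\xi$ supported in $(x,x+4kT]\times Z^{d-1}$. At any fixed time, each tube a.s. contains finitely many particles, since their expected number is finite. Define

$$
w_i=W(\xi_{iT};x+ivT,\cdot)\wedge M,\qquad\delta_i=\pi_Nw_i-w_{i+1}.
$$

Then $\delta_i\le M$, and $w_0=W(\xi;x,\cdot)$ by (3.4). Furthermore,

$$
h(\xi_{kT};x+kvT,0)\ge w_k(0)=\pi_N^kw_0(0)-\sum_{i=0}^{k-1}\pi_N^{k-1-i}\delta_i(0). \tag{3.8}
$$

Let $\chi_i(a)$ be the indicator that $|a|\le R'/2$, $a\notin Q$ and $\delta_i(a)>\epsilon_NN+N^{3/4}$. By Lemma 4(a) and the Markov property, outside an event of probability $N^{d+1}\exp(-N^{1/5})$ we have, for all $i<k$ and all $a$,

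$$
\delta_i(a)\le\epsilon_NN+N^{3/4}+M1_{\{|a|>R'/2\}}+6N1_Q(a)+6N\chi_i(a). \tag{3.9}
$$

We insert these five terms into the sum in (3.8). The first two contribute at most $(\epsilon_N+N^{-1/4})N'$. The third contributes at most $CkM\exp(-c(N')^{1/8})\le1$, by $\pi_N^l\le\pi_{lN}$, (3.2) and (3.3).

For the fourth term, (3.2) gives $\pi_N^l1_Q(0)\le CR_N(lN)^{-1/2}$ for $l\ge1$. Its contribution is therefore at most

$$
6N\Big(1+CN^{1/16}\sum_{l=1}^{k-1}l^{-1/2}\Big)\le CN'N^{1/16}k^{-1/2}\le CN'N^{-1/16}.
$$

This estimate expresses the flow of particles around the bad region. It has no counterpart for finitely many lanes.

For the last term, put $V_i=\pi_N^{k-1-i}\chi_i(0)\in[0,1]$. By Lemma 4(b), its conditional mean given the process up to time $iT$ is at most $1/N$. So

$$
E^{\omega'}\exp\Big(\sum_iV_i\Big)\le(1+2/N)^k\le3.
$$

Except with probability $3e^{-\sqrt k}$, the last term thus contributes at most $6N\sqrt k\le6N'N^{-1/8}$.

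It remains to replace $\pi_N^k$ by $\pi_{N'}$. Their difference is a nonnegative kernel. By (3.1), its total mass is at most $CkN^{-1/2}$. Hence

$$
\pi_{N'}w_0(0)-\pi_N^kw_0(0)\le CMkN^{-1/2}\le CN'N^{-1/4}.
$$

Collecting these bounds gives

$$
h(\xi_{kT};x+kvT,0)\ge\pi_{N'}w_0(0)-(\epsilon_N+CN^{-1/16})N',
$$

except with probability $N^{d+1}\exp(-N^{1/5})+3e^{-\sqrt k}\le(N')^{-3}$. For large $N$,

$$
\epsilon_{N'}-\epsilon_N=(1-k^{-1/20})N^{-1/20}\ge CN^{-1/16}.
$$

So $\omega'$ conducts at $(x,0)$ on scale $N'$, as required. ∎

*Proof of Theorem 1.* We may assume $\epsilon<1$. Choose

$$
b=\lfloor\rho^{-1/(d+1)}\rfloor,\qquad\tau=\frac1{\rho b^{d-1}}.
$$

If $\rho_0$ is small enough, then $b\ge b_0$ and $\tau\in[b^2,2b^2]$. Keep $\rho$ fixed and let $T\to\infty$. Put $N=T/\tau$ and $x=-vT$, so that $b^{1-d}N=\rho T$.

Start the process from $\mu$. Give first class to the configuration $\xi$ of particles in $(x,x+4T]\times Z^{d-1}$, and second class to all others. Since $\mu$ has density $\rho$,

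$$
N^{-1}\max_{j\ge0}\big|h(\xi;x+j\tau,0)-(4N-j)^+\big|\to0
$$

in probability. Hence $EW(\xi;x,a)=4N+o(N)$, and this mean does not depend on $a$. Proposition 2, (3.1) and (3.4) now give

$$
Eh(\xi_T;0,0)\ge(4-\epsilon)N-o(N).
$$

The labelled system is invariant in law under transverse translations. In computing expectations, we may therefore count particles according to their initial lane instead of their final lane. Thus

$$
E\,\#\{i\in\xi:Y_i(0)=0,\ X_i(T)>0\}\ge(4-\epsilon)\rho T-o(T). \tag{3.10}
$$

The integral $\int_0^T\phi(\mu S(t))dt$ is the expected net number of crossings of the bond $(0,e)$. By the same invariance, it equals the expected net number of crossings between columns $0$ and $1$ made by particles that start in lane $0$:

$$
\int_0^T\phi(\mu S(t))\,dt=E\sum_{i:Y_i(0)=0}\big[1\{X_i(T)>0\}-1\{X_i(0)>0\}\big].
$$

Particles starting to the right of $x+4T=(4-v)T\ge3T$ contribute $o(1)$, since they jump left at rate at most $2$. For the remaining particles, the first indicators are bounded below by (3.10). The second indicators have expected sum $(4-v)\rho T+O(1)$. Therefore

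$$
\liminf_{T\to\infty}\frac1T\int_0^T\phi(\mu S(t))\,dt\ge(v-\epsilon)\rho .
$$

Reflection of the first coordinate produces a model of the same kind, with the signs of $v$ and $\phi$ reversed. Applying the lower bound to it, with a smaller $\rho_0$ if necessary, gives the upper bound. ∎

## 4. Existence of stationary distributions with nonzero flux

We now prove Proposition 1, Corollary 1 and Theorem 2. The pair $(\omega,\eta_t)$ is a Feller process on the compact space $[0,1]^{Z^d}\times\{0,1\}^{Z^d}$. So for $\mu\in\mathcal S$, the averages $T^{-1}\int_0^T\mu S(t)dt$ have weak limit points, and all of these are equilibria.

*Proof of Proposition 1.* Let $\mu$ be an equilibrium, and put $f_y=n^{-1}\sum_{x=1}^n\eta(x,y)$. Then

$$
\mathcal Lf_0^2=2\gamma f_0\sum_{y\sim0}(f_y-f_0)+O(1/n).
$$

Integrating and using translation invariance gives $\sum_{y\sim0}\int(f_y-f_0)^2d\mu=O(1/n)$. The limiting densities of the lanes, which exist by the ergodic theorem, are therefore all equal. Their common value $\bar\eta$ is also the limit of the averages over large cubes.

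The evolution conserves $\bar\eta$, since the number of particles in a cube changes only through its boundary. Moreover, $\bar\eta$ is translation invariant and $\mathbb P$ is ergodic, so $\bar\eta$ is independent of $\omega$. Conditioning on $\bar\eta$ thus writes $\mu$ as a mixture of equilibria that have a density.

Uniqueness follows from the coupling argument of Liggett (1976). Run two copies $\eta_t,\zeta_t$ in the same environment, with a common Poisson clock for each directed bond. Under any translation invariant initial law, $P(\eta_t(0)\ne\zeta_t(0))$ is nonincreasing. Its derivative is strictly negative if adjacent discrepancies of opposite type have positive probability.

A stationary, translation invariant law of $(\omega,\eta,\zeta)$ therefore has no such adjacent pair. A discrepancy can be exchanged, at a positive rate, with any neighboring site at which the two copies agree. Induction on the distance then shows that there are no discrepancies of opposite type at all. So $\eta\le\zeta$ or $\zeta\le\eta$ a.s. If both marginals have density $\rho$, the ergodic theorem gives

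$$
\eta=\zeta\quad\text{a.s.} \tag{4.1}
$$

Given two equilibria of density $\rho$, start them conditionally independently given $\omega$, and take a limit point of the time averages of the coupled process. By (4.1), they are equal. ∎

*Proof of Corollary 1.* Take $\epsilon=|v|/2$ and $\mu=\mathbb P\times\nu_{\rho_0}$ in Theorem 1. Since $\phi$ is continuous and affine, any limit point of the time averages is an equilibrium whose flux is nonzero and has the sign of $v$. By Proposition 1, the same is true of some $\mu_\rho$. The empty and full configurations have zero flux, so $0<\rho<1$. A reversible distribution has zero flux through every bond, which gives the last assertion. ∎

*Proof of Theorem 2.* By reflection, assume $\mathbb E\log(p_0/q_0)>0$. By Corollary 1, it is enough to show that $v>0$ for small $\gamma$. In this proof, constants depend on $d$ and the law of $p_0$, but not on $\gamma$.

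We use the following case of the effective criterion of Sznitman (2002). Consider a nearest neighbor walk in an i.i.d. environment on $Z^d$, $d\ge2$, with all transition probabilities at least $\kappa>0$. Let $u=u(\omega)$ be the probability that the walk started at $0$ leaves $(-L+2,L+2)\times(-L,L)^{d-1}$ through the right face. There are constants $c_1,c_2$, depending only on $d$, such that the speed in direction $e$ is positive provided that

$$
c_2\big(\log(1/\kappa)\big)^{3(d-1)}L^{4d-3}\,\mathbb E(u^{-1}-1)^s<1 \tag{4.2}
$$

for some $L\ge c_1$ and $s\in(0,1]$. For our jump chain we may take $\kappa=\gamma/2$ when $\gamma$ is small.

Choose $s\in(0,1]$ with $\lambda=\mathbb E(q_0/p_0)^s<1$. Let $L$ be an integer, and let $u_0$ be the value of $u$ for $\gamma=0$. The gambler's ruin formula gives

$$
u_0^{-1}-1\le\sum_{j=0}^{L+1}\ \prod_{i=-L+3}^{j}\frac{q_{(i,0)}}{p_{(i,0)}},
$$

so $\mathbb E(u_0^{-1}-1)^s\le C\lambda^L$.

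Since $p_0$ is bounded away from $0$ and $1$, we have $u_0\ge e^{-CL}$, and the mean exit time for $\gamma=0$ is at most $e^{CL}$. Considering only paths with no change of lane gives $u\ge u_0-2(d-1)\gamma e^{CL}$. Hence there is a $C_1$ such that

$$
u^{-1}\le u_0^{-1}+\gamma e^{C_1L}\qquad\text{whenever }\gamma e^{C_1L}\le1.
$$

Take $L=\lfloor\log(1/\gamma)/(2C_1)\rfloor$. Then $\mathbb E(u^{-1}-1)^s\le C\lambda^L+\gamma^{s/2}$, which decays like a positive power of $\gamma$. The other factors in (4.2) grow like a power of $\log(1/\gamma)$. So (4.2) holds for small $\gamma$. ∎

## 5. The case of six or more dimensions

To prove Theorem 3, we bound a variance by a sum of squared influences, and bound those by a Green function. This strategy is familiar in stochastic homogenization; see Gloria and Otto (2011). Five symmetric directions also appear in the work of Bolthausen, Sznitman and Zeitouni (2003) on a single particle.

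*Proof of Theorem 3.* Start from $\mathbb P\times\nu_\rho$, and put $F=\sum_{x=1}^n\eta_t(x,0)$. Its mean is $\rho n$. We claim that

$$
\operatorname{Var}F\le Cn\qquad\text{for all }t\text{ and }n. \tag{5.1}
$$

Let $u_{s,x}(\eta)=E^\omega[\eta_s(x,0)\mid\eta_0=\eta]$ and $g_s(y)=P_y(Y_s=0)$. Suppose $\eta$ and $\eta'$ differ at one site, which lies in lane $y$. Regard the extra particle as second class. Its transverse coordinate is a simple random walk, so

$$
\sum_{x\in Z}|u_{s,x}(\eta)-u_{s,x}(\eta')|=g_s(y). \tag{5.2}
$$

We will use the following observation three times. Let $\Delta(x',x)$ be random variables such that $E|\Delta(x',x)|$ depends only on $x-x'$, and $\sum_x|\Delta(x',x)|\le K$ for a constant $K$. Then

$$
\sum_{x'}E\Big(\sum_{x=1}^n\Delta(x',x)\Big)^2\le K\sum_{x=1}^n\sum_{x'}E|\Delta(x',x)|\le nK^2. \tag{5.3}
$$

In each application, $\Delta(x',x)$ is the effect at $(x,0)$ of a change made in column $x'$, with the transverse position of the change held fixed. The first hypothesis follows from translation invariance.

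Decompose the variance as

$$
\operatorname{Var}F=E\operatorname{Var}(F\mid\omega,\eta_0)+E\operatorname{Var}\big(E[F\mid\omega,\eta_0]\,\big|\,\omega\big)+\operatorname{Var}E[F\mid\omega]. \tag{5.4}
$$

The first term is the expected quadratic variation of the martingale $\sum_{x=1}^nu_{t-s,x}(\eta_s)$, $0\le s\le t$. It is therefore at most

$$
C\int_0^t\sum_{\{z,z'\}}E\Big(\sum_{x=1}^n\big[u_{t-s,x}((\eta_s)_{z,z'})-u_{t-s,x}(\eta_s)\big]\Big)^2ds,
$$

where the sum is over all nearest neighbor bonds. An exchange changes at most two sites. By (5.2) and (5.3), this expression is at most

$$
Cn\int_0^\infty\sum_yg_s(y)^2ds=Cn\int_0^\infty g_{2s}(0)\,ds\le Cn.
$$

For the second term in (5.4), apply the Efron–Stein inequality to the independent variables $\eta_0(z)$. By (5.2) and (5.3), the result is at most $n\sum_yg_t(y)^2\le n$.

For the third term, let $\omega'$ be obtained from $\omega$ by resampling $p_z$ at one site $z$ in lane $y$. Duhamel's formula gives

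$$
E^{\omega'}\eta_t(x,0)-E^\omega\eta_t(x,0)=\int_0^tE^{\omega'}\big[(\mathcal L^{\omega'}-\mathcal L^\omega)u_{s,x}(\eta_{t-s})\big]ds,
$$

where $u_{s,x}$ is computed in $\omega$. The two generators differ in two jump rates, each by at most $1$, and both jumps are within lane $y$. By (5.2),

$$
\sum_x\big|E^{\omega'}\eta_t(x,0)-E^\omega\eta_t(x,0)\big|\le4\int_0^\infty g_s(y)\,ds.
$$

The Efron–Stein inequality and (5.3) now bound the third term by

$$
Cn\sum_y\Big(\int_0^\infty g_s(y)\,ds\Big)^2=Cn\int_0^\infty s\,g_s(0)\,ds.
$$

Since $g_s(0)\le C(1+s)^{-(d-1)/2}$, the last integral is finite for $d\ge6$. This proves (5.1).

The bound $E(F-\rho n)^2\le Cn$ passes to every limit point of the time averages of $(\mathbb P\times\nu_\rho)S(t)$. Each such limit point is therefore an equilibrium of density $\rho$. Thus $\rho\in\mathcal R$, every limit point equals $\mu_\rho$, and the stated variance bound holds.

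To obtain convergence without averaging, couple $\eta_t$ with a copy $\zeta_t$ started from $\mu_\rho$, as in Section 4. By (4.1), the time averages of $P(\eta_t(0)\ne\zeta_t(0))$ tend to zero. This probability is nonincreasing, so it tends to zero itself. Hence $(\mathbb P\times\nu_\rho)S(t)\to\mu_\rho$.

The final assertion is Theorem 1 applied to $\mu=\mu_\rho$. ∎

## References

G. Amir, C. Bahadoran, O. Busani and E. Saada, *Invariant measures for multilane exclusion process*, arXiv:2105.12974 (2021).

C. Bahadoran and T. Bodineau, *Quantitative estimates for the flux of TASEP with dilute site disorder*, Electron. J. Probab. **23** (2018), no. 44.

C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada, *Euler hydrodynamics for attractive particle systems in random environment*, Ann. Inst. H. Poincaré Probab. Statist. **50** (2014), 403–424.

C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada, *Constructive Euler hydrodynamics for one-dimensional attractive particle systems*, arXiv:1701.07994 (2017).

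N. Berger, A. Drewitz and A. F. Ramírez, *Effective polynomial ballisticity conditions for random walk in random environment*, Comm. Pure Appl. Math. **67** (2014), 1947–1973.

E. Bolthausen, A.-S. Sznitman and O. Zeitouni, *Cut points and diffusive random walks in random environment*, Ann. Inst. H. Poincaré Probab. Statist. **39** (2003), 527–555.

M. Bramson and T. M. Liggett, *Exclusion processes in higher dimensions: Stationary measures and convergence*, Ann. Probab. **33** (2005), 2255–2313.

L. Chayes and T. M. Liggett, *One dimensional nearest neighbor exclusion processes in inhomogeneous and random environments*, J. Stat. Phys. **129** (2007), 193–203.

A. Gloria and F. Otto, *An optimal variance estimate in stochastic homogenization of discrete elliptic equations*, Ann. Probab. **39** (2011), 779–856.

T. M. Liggett, *Coupling the simple exclusion process*, Ann. Probab. **4** (1976), 339–356.

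T. M. Liggett, *Interacting Particle Systems*, Springer-Verlag, New York, 1985.

OpenAI, *A directional zero–one law under strict ellipticity*, preprint, github.com/openai/math (2026a).

OpenAI, *Directional transience implies ballisticity*, preprint, github.com/openai/math (2026b).

R. Ramaswamy and M. Barma, *Transport in random networks in a field: interacting particles*, J. Phys. A **20** (1987), 2973–2988.

T. Seppäläinen, *Existence of hydrodynamics for the totally asymmetric simple K-exclusion process*, Ann. Probab. **27** (1999), 361–415.

F. Solomon, *Random walks in a random environment*, Ann. Probab. **3** (1975), 1–31.

A.-S. Sznitman, *An effective criterion for ballistic behavior of random walks in random environment*, Probab. Theory Related Fields **122** (2002), 509–544.

A.-S. Sznitman and M. Zerner, *A law of large numbers for random walks in random environment*, Ann. Probab. **27** (1999), 1851–1869.

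G. Tripathy and M. Barma, *Driven lattice gases with quenched disorder: Exact results and different macroscopic regimes*, Phys. Rev. E **58** (1998), 1911–1926.

M. P. W. Zerner, *A non-ballistic law of large numbers for random walks in i.i.d. random environment*, Electron. Comm. Probab. **7** (2002), 191–197.

M. P. W. Zerner and F. Merkl, *A zero-one law for planar random walks in random environment*, Ann. Probab. **29** (2001), 1716–1732.
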